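\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\newcommand{\rr}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\sM}{\mathsf M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1.}}

\begin{document}

\title[Cutoff for the Keller--Segel particle system]{Spectral gap and cutoff for the Keller--Segel particle system in the whole subcritical regime}
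\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ planar Brownian particles with the Keller--Segel attraction of strength $\theta\in(0,2)$, which is the whole range in which they do not collapse. We determine how long the system remembers its initial configuration, in total variation and with labelled particles. The configuration seen from its barycenter is forgotten at time $N^{1/\lambda_*+o(1)}$, where $\lambda_*\in(1,2]$ is an eigenvalue of one of two explicit operators on the plane. From then on, the law is asymptotically the explicit one of the system started from a total collision. The barycenter is forgotten at a time of order $N$. In self-similar variables these are two cutoff phenomena, and the second has a Gaussian profile. We also show that the spectral gap equals $1$ for all $N$ and $\theta$. The Hessian of the potential is unbounded below and the particles collide, so the usual curvature arguments are not available. We rely instead on plurisubharmonicity and on a linearization scheme for the entropy.
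\end{abstract}

\maketitle

\section{Introduction}

\subsection{Informal introduction of the problem}
Fix $\theta\in(0,2)$. The Keller--Segel particle system is
\begin{equation}\label{eq:X}
\dd X^i_t=\dd B^i_t-\frac\theta N\sum_{j\ne i}\frac{X^i_t-X^j_t}{|X^i_t-X^j_t|^2}\,\dd t,\qquad i=1,\dots,N,
\end{equation}
where the $B^i$ are independent planar Brownian motions. For $\theta\ge2$ it would explode in finite time \cite{FT1}. For $\theta<2$ it lives forever, although particles collide. Tardy \cite{T} constructed it as a Feller process starting from any configuration. He also showed \cite[Proposition 19]{T} that if all the particles start at the origin, then $X_t/\sqrt t$ has the law
$$
\Pi(\dd x)=Z_N^{-1}e^{-|x|^2/2}\mu(x)\,\dd x,\qquad\mu(x)=\prod_{i\ne j}|x^i-x^j|^{-\theta/N}.
$$
It is natural to ask whether this explicit law describes the system for every initial configuration, and from which time on when $N$ is large. We answer both questions for all $\theta\in(0,2)$.

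\subsection{Self-similar variables and relaxation rates}
Set $g(z)=-2\theta\log|z|$. To a configuration $x$ we associate its barycenter $\bar x$ and the measures $m=N^{-1}\sum_j\delta_{x^j}$ and $m^i=m-N^{-1}\delta_{x^i}$. The process $Y_s=e^{-s}X_{e^{2s}-1}$ solves, for a new Brownian motion,
\begin{equation}\label{eq:Y}
\dd Y^i_s=\sqrt2\,\dd B^i_s-Y^i_s\,\dd s+\nabla g*m^i_s(Y^i_s)\,\dd s .
\end{equation}
For a measure $m$ on $\rr^2$, let $\Gamma(m)$ be the probability density proportional to $\exp(g*m-|z|^2/2)$. There is exactly one bounded probability density $\rho$ with finite second moment such that $\rho=\Gamma(\rho)$, and it is smooth and radial; see \cite{BDP,BKLN} and the introductions of \cite{CD,EM}. This is the self-similar profile of the Keller--Segel equation. With $V=-\log\rho$, the field $\nabla V(z)-z$ and all its derivatives are bounded, and
$$
\Delta V=2+4\pi\theta\rho,\qquad\int|z|^2\rho=2-\theta .
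$$
On the space $L^2_0$ of centered functions of $L^2(\rho)$ we define
$$
\cL=\Delta-\nabla V\cdot\nabla,\qquad\cK\zeta=g*(\zeta\rho)-\int g*(\zeta\rho)\,\dd\rho,\qquad\cA=(1-\cK)\cL .
$$
The operator $\cL$ drives one tagged particle, and $\cA$ is the adjoint of the linearized Keller--Segel equation. Let $\cH\subset L^2_0$ be the form domain of $\cL$, with the norm $\|\nabla\varphi\|_{L^2(\rho)}$. We prove the following in Section \ref{sec:complex}.

\begin{lemma}\label{lem:spec}
The operator $\cK$ is compact, self-adjoint and positive, and $\|\cK\|<1$. The operators $-\cL$ on $L^2_0$ and $-\cA$ on $\cH$ are self-adjoint with discrete spectrum. The linear functions are eigenfunctions of $-\cA$ with eigenvalue $1$. Let $\lambda_*$ be the smallest among the eigenvalues of $-\cL$, and those of $-\cA$ on the orthogonal complement of the linear functions. Then $\lambda_*\in(1,2]$.
\end{lemma}

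\subsection{Methodological originality}
The Hessian of $-\log\mu$ is not bounded below. But if we identify $\rr^2$ with $\mathbb C$, this function is plurisubharmonic, precisely because the interaction is attractive. H\"ormander's estimate then gives the exact spectral gap, as well as Lemma \ref{lem:spec}.

A gap does not give the mixing time, since the initial entropy is of order $N$. A logarithmic Sobolev inequality gives the order $\log N$ in the variable $s$, but not the constant. To obtain the constant we show that once the entropy is polynomially smaller than $N$, it decays at the rate $2\lambda_*$. For this we compare \eqref{eq:Y} with independent particles. The two laws on path space are singular because of the collisions. However, truncating the force at distance $N^{-30}$ hardly moves the particles, and the truncated force has a quadratic cost which we can control.

\subsection{The Dirichlet form theory}\label{sub:dir}
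For fixed $\theta$, the assumptions of \cite{T} hold for all large $N$. Indeed, its condition (H) fails only if $2N/\theta=n-(n-4)/(2n-5)$ for some integer $n\ge4$, and the reduced denominator of this fraction is at least $(2n-5)/3$. Moreover $(k-1)(2-\theta k/N)>1$ for $2\le k\le N$ and $N$ large. Hence, by \cite[Theorem 8, Remark 5]{T}, equation \eqref{eq:X} has from every point a global solution in the classical sense, which is unique in law. It is a Feller process, associated with the closure of $\frac12\int|\nabla F|^2\mu\,\dd x$ on $C_c^\infty$. It follows (Appendix \ref{app:mehler}) that $Y$ is the $\Pi$-reversible diffusion associated with the closure of $\int|\nabla F|^2\dd\Pi$. We call $\mathcal D$ the domain of this form.

\subsection{Comparison with other results}
For the Keller--Segel equation, convergence to $\rho$ at the optimal rate is due to Campos and Dolbeault \cite{CD} and to Ega\~na and Mischler \cite{EM}. The bound $\|\cK\|<1$ and the gap $1$ of $\cA$ go back to \cite{CD}; our proof is different. For the particles, see \cite{BJW,CRS} for entropy estimates on the torus and \cite{T1} for compactness on the plane. These works concern the empirical measure or the entropy per particle, and not the total variation between laws of the whole system.

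Cutoff is known for the Dyson--Ornstein--Uhlenbeck process \cite{BCL} and for diffusions with nonnegative curvature \cite{CF,Sal}, where convexity is essential. We know of no earlier cutoff result for a singular attractive system. We borrow from Lubetzky and Sly \cite{LS} the idea of using a non-sharp logarithmic Sobolev inequality on a short part of the time interval.

Spectral gaps uniform in $N$ for attractive logarithmic interactions are studied in \cite{BKM}, and partition functions in \cite{DRG}. Uniform logarithmic Sobolev inequalities for repulsive Coulomb gases are proved in \cite{Ros,GLNW}. H\"ormander's estimate was used by Chafa\"\i\ \cite{Cha} to find the optimal Poincar\'e constant of the Ginibre gas, and by Boursier and Lebl\'e \cite{BL} for the one-component plasma. Theorem \ref{thm:gap} applies this idea to the attractive gas. The scheme of Section \ref{sec:lsi}, a defective inequality obtained by conditioning and then tightened, is the one of S.~Wang \cite{W} for smooth convex energies. Lemma \ref{lem:dec} is a version, for unbounded kernels, of an estimate of Jabin and Z.~Wang \cite{JW}.

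\section{Main results}
We write $\|\cdot\|_{TV}$ for the supremum over events. Let $\cX_N(A)$ be the set of configurations with $\bar x=0$ and $\max_i|x^i|\le A$, and set
$$
d_N(t)=\sup_{x,y\in\cX_N(1)}\|\Law_x(X_t)-\Law_y(X_t)\|_{TV}.
$$

\begin{thm}[Main Theorem]\label{thm:main}
Fix $\theta\in(0,2)$ and $A>0$.

(i) If $\gamma>1/\lambda_*$, there is $c>0$ such that for all large $N$, all $x\in\cX_N(A)$ and all $t\ge N^\gamma$,
$$
\big\|\Law_x\big(X_t/\sqrt{1+t}\big)-\Pi\big\|_{TV}\le N^{-c}.
$$
In particular $d_N(N^\gamma)\to0$.

(ii) If $\gamma<1/\lambda_*$, then $d_N(N^\gamma)\to1$.

(iii) For all $r\in\rr$, uniformly over the configurations with $\max_i|x^i|\le A$,
$$
\big\|\Law_x\big(Y_{\frac12\log N+r}\big)-\Pi\big\|_{TV}-\operatorname{erf}\Big(\frac{|\bar x|e^{-r}}{\sqrt8}\Big)\longrightarrow0\qquad\mbox{as }N\to\infty .
$$
\end{thm}

\begin{rk}
(i) The initial configurations are deterministic and may contain clusters of any size. By point (i), after time $N^\gamma$ the system is within $2N^{-c}$ of the one whose particles all start at $\bar x$.

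(ii) Thus $Y$ has a cutoff at $\frac12\log N$, with a window of order $1$. Restricted to centered initial configurations, it has an earlier cutoff at $(\log N)/(2\lambda_*)$. We do not identify the window of the latter, and we have no closed formula for $\lambda_*$.
\end{rk}

\begin{thm}[Spectral gap]\label{thm:gap}
For all $\theta\in(0,2)$, all $N\ge2$ and all $F\in\mathcal D$, we have $\Var_\Pi(F)\le\int|\nabla F|^2\dd\Pi$. Equality holds for the coordinates of $\bar x$.
\end{thm}

We shall need the next inequality as a tool. Its constant is not explicit.

\begin{prop}\label{prop:lsi}
There is $C$ such that $\Ent_\Pi(F^2)\le C\int|\nabla F|^2\dd\Pi$ for all large $N$ and all $F\in\mathcal D$.
\end{prop}

\section{Structure of the paper and notation}
Section \ref{sec:complex} contains the arguments from complex analysis. Section \ref{sec:apriori} gathers a priori estimates, and Proposition \ref{prop:lsi} is proved in Section \ref{sec:lsi}. The core of the paper is Section \ref{sec:sharp}, where we obtain the sharp decay of the entropy. We conclude in Section \ref{sec:end}. Some technical proofs are postponed to the Appendix.

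Unless otherwise stated, the constants $c,C$ depend only on $\theta$ and on the parameters fixed in each statement, and $N$ is large. We set $\la z\ra=(1+|z|^2)^{1/2}$, $\rho_N=\rho^{\otimes N}$, $\xi=m-\rho$ and $\kappa_0=\|\nabla^2V\|_\infty$. We denote by $P_u$ the semigroup of $\cL$, by $H(\cdot|\cdot)$ the relative entropy and by $W_1,W_2$ the Wasserstein distances. The map $x\mapsto W_2(m,\rho)$ is $N^{-1/2}$-Lipschitz, and we put
$$
G_\e=\{x:W_2(m,\rho)\le\e\}.
$$
Since $\rho$ is bounded, for $x\in G_\e$, $z\in\rr^2$ and $r>0$,
\begin{equation}\label{eq:mass}
m(B(z,r))\le Cr^2+\e^2r^{-2}.
\end{equation}
For a symmetric kernel $\kappa$ on $\rr^2\times\rr^2$, we call $\kappa^c$ the kernel obtained by centering it with respect to $\rho$ in both variables, and we set
$$
\cE_\kappa(x)=\frac1N\sum_{i\ne j}\kappa^c(x^i,x^j).
$$

For a probability $\nu=F^2\Pi$ with $F\in\mathcal D$, we set $I(\nu)=4\int|\nabla F|^2\dd\Pi$. Under $\Pi$, the law of $x^i$ given the other particles is $\Gamma(m^i)$. Under $\nu$ it has a density $q_i=\varphi^2\Gamma(m^i)$. With $I^{(i)}=4\int|\nabla\varphi|^2\dd\Gamma(m^i)$, we have $\sum_i\E_\nu I^{(i)}\le I(\nu)$. Inequalities involving $I$ are proved for bounded Lipschitz functions, and extend by density and Fatou's lemma. Along the dynamics, $\nu_s$ is the law of $Y_s$, $H_s=H(\nu_s|\Pi)$ and $I_s=I(\nu_s)$. If $\nu_0$ has a bounded density, then $\frac{\dd}{\dd s}H_s=-I_s$.

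We freely use the entropy inequality $\E_\nu\Psi\le H(\nu|\nu')+\log\int e^\Psi\dd\nu'$, Pinsker's inequality, and the tensorization inequality $H(\nu|\rho_N)\le\sum_i\E_\nu H(q_i|\rho)$. We also use the classical facts on logarithmic Sobolev inequalities found in \cite{BGL}: stability under products and bounded perturbations, Rothaus' tightening by a Poincar\'e inequality, Gaussian concentration, hypercontractivity, and the transport inequality $W_2^2\le CH$.

\section{The complex structure}\label{sec:complex}
We use \cite[Theorem 2.2.1$'$]{Hor}. Let $\phi$ be plurisubharmonic on $\mathbb C^n$, with $(\partial_j\bar\partial_k\phi)\ge\omega\,\mathrm{Id}$ in the sense of distributions, for some continuous $\omega>0$. If $F\in H^1_{loc}$ and the right-hand side below is finite, there is $u$ such that
\begin{equation}\label{eq:hor}
\bar\partial u=\bar\partial F\qquad\mbox{and}\qquad\int|u|^2e^{-\phi}\le\int\omega^{-1}|\bar\partial F|^2e^{-\phi}.
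\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
The measure $\mu$ is locally finite \cite[Lemma 6]{T} and homogeneous, so $Z_N<\infty$. Let $F\in C_c^\infty$ be real, so that $|\bar\partial F|^2=|\nabla F|^2/4$. We apply \eqref{eq:hor} with $\phi=|x|^2/2-\log\mu$ and $\omega=1/2$, and get $\int|u|^2\dd\Pi\le\frac12\int|\nabla F|^2\dd\Pi$.

The function $h=F-u$ is entire and belongs to $L^2(\Pi)$. Since $\Pi$ is invariant under $x\mapsto e^{i\alpha}x$, the mean value property gives $\int(h-h(0))^p\,\dd\Pi=0$ for $p=1,2$. Hence $\Var(\mathrm{Re}\,h)=\Var(\mathrm{Im}\,h)=\Var(\mathrm{Im}\,u)$, and
$$
\Var(F)\le2\Var(\mathrm{Re}\,u)+2\Var(\mathrm{Re}\,h)\le2\int|u|^2\dd\Pi\le\int|\nabla F|^2\dd\Pi .
$$
The equality case holds because $\bar x$ is Gaussian with covariance $N^{-1}\mathrm{Id}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:spec}]
\step1 Let $d(z,y)=|z-y|/(\la z\ra\la y\ra)\le1$ be the chordal distance on the Riemann sphere, and let $\Lambda=-\log d$. The kernel of $\cK$ is $k=2\theta\Lambda^c$. Since $\rho\le C\la z\ra^{-4}$, the norm $\|k(\cdot,y)\|_{L^4(\rho)}$ is bounded in $y$. So $\cK$ is compact and self-adjoint, and $\cK\zeta$ is a bounded function. As $-\Delta\cK\zeta=4\pi\theta\zeta\rho$ has zero mass, Plancherel's formula gives, for complex $\zeta\in L^2_0$,
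\begin{equation}\label{eq:K}
\int|\bar\partial\cK\zeta|^2\dd z=\frac14\int|\nabla\cK\zeta|^2\dd z=\pi\theta\la\cK\zeta,\zeta\ra .
\end{equation}
In particular $\cK$ is positive.

All our operators are real and commute with rotations. So it suffices to consider eigenfunctions of the form $f(r)e^{-in\alpha}$ with $n\ge0$. A centered function $\zeta$ of this form is orthogonal to the entire functions of $L^2(\rho)$. Thus \eqref{eq:hor} with $\phi=V$ yields
\begin{equation}\label{eq:hor1}
\|\zeta\|^2\le\int\frac{|\bar\partial\zeta|^2}{1/2+\pi\theta\rho}\,\dd\rho .
\end{equation}
If $\cK\zeta=a\zeta$ with $a>0$, then \eqref{eq:hor1} and \eqref{eq:K} give $\|\cK\zeta\|^2<\la\cK\zeta,\zeta\ra$, that is $a<1$.

\step2 The operator $\cL$ has compact resolvent because $\frac14|\nabla V|^2-\frac12\Delta V\to\infty$. By Step 1, the form $\la(1-\cK)\cL\varphi,\cL\varphi\ra$ is closed and positive in $\cH$, and its domain is compactly embedded. Its operator is $-\cA$. Since $\rho\,\cL z_j=\partial_j\rho$, we find $\cA z_j=-z_j$.

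Let $\cA\varphi=-\lambda\varphi$ and $\zeta=-\cL\varphi=\lambda\varphi+\cK\zeta$. We use \eqref{eq:hor1}, the inequality $|a+b|^2/(s+t)\le|a|^2/s+|b|^2/t$, and \eqref{eq:K}. This gives $\|\zeta\|^2\le2\lambda^2\|\bar\partial\varphi\|^2+\la\cK\zeta,\zeta\ra$. On the other hand,
$$
\la(1-\cK)\zeta,\zeta\ra=\lambda\|\nabla\varphi\|^2=2\lambda(\|\partial\varphi\|^2+\|\bar\partial\varphi\|^2).
$$
Hence $\lambda\ge1$, and $\lambda=1$ forces $\varphi=c\bar z^n$. In that case $\zeta\sim n\varphi$ at infinity, while $\zeta-\varphi=\cK\zeta$ is bounded. So $n=1$.

If $\cL\varphi=-\lambda\varphi$, then $\lambda^2\|\varphi\|^2>\la(1-\cK)\cL\varphi,\cL\varphi\ra\ge\|\nabla\varphi\|^2=\lambda\|\varphi\|^2$, so $\lambda>1$.

Finally, for $\varphi\in C^2$ with polynomially bounded derivatives, set
$$
\mathsf B_\varphi(z,y)=-\theta\,\frac{(\nabla\varphi(z)-\nabla\varphi(y))\cdot(z-y)}{|z-y|^2},\qquad\bar{\mathsf B}_\varphi=\int\mathsf B_\varphi(\cdot,y)\rho(\dd y).
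$$
An integration by parts shows that, up to an additive constant,
\begin{equation}\label{eq:A}
\cA\varphi=\Delta\varphi-z\cdot\nabla\varphi+2\bar{\mathsf B}_\varphi .
\end{equation}
So $|z|^2-(2-\theta)$ is an eigenfunction of $-\cA$ with eigenvalue $2$, and $\lambda_*\le2$.
\end{proof}

\section{A priori estimates}\label{sec:apriori}
Let $a=1-\theta/2$ and $J(x)=N^{-2}\sum_{i\ne j}|x^i-x^j|^{-a}$. The next lemma is a static form of the two-particle moment method of \cite{FT2,T1}.

\begin{lemma}\label{lem:mom}
We have $\big|\E_\nu|x|^2-2N+\theta(N-1)\big|\le(I(\nu)\E_\nu|x|^2)^{1/2}$ and $\E_\nu[|x|^2/N+J]\le C(1+I(\nu)/N)$.
\end{lemma}

\begin{proof}
Let $\Theta$ be a smooth vector field with polynomial growth, such that $|\Theta^i-\Theta^j|/|x^i-x^j|$ is bounded. We regularize $\mu$, integrate by parts and use dominated convergence, and find
$$
\big|\E_\nu[\operatorname{div}\Theta+\Theta\cdot\nabla\log\mu-\Theta\cdot x]\big|\le(I(\nu)\E_\nu|\Theta|^2)^{1/2}.
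$$
The choice $\Theta=x$ gives the claims on $|x|^2$.

Next let $\omega(z)=(|z|^2+\e)^{-a/2}$, $\omega_{ij}=\omega(x^i-x^j)$ and $\Theta^i=N^{-1}\sum_j\omega_{ij}(x^i-x^j)$. Then $|\Theta|^2\le C(N+|x|^2)$ and $\operatorname{div}\Theta\ge(2-a)N^{-1}\sum_{i\ne j}\omega_{ij}$. Moreover
$$
\Theta\cdot\nabla\log\mu=-\frac{2\theta}{N^2}\sum_i\sum_{j,l\ne i}\omega_{ij}\frac{(x^i-x^j)\cdot(x^i-x^l)}{|x^i-x^l|^2}.
$$
Consider three distinct indices, and let $e_1+e_2+e_3=0$ be the sides of their triangle. The six corresponding terms of the sum add up to
$$
\sum_n\omega(e_n)-\Big(\sum_n\omega(e_n)e_n\Big)\cdot\Big(\sum_n|e_n|^{-2}e_n\Big).
$$
The last product is nonnegative, because both weights are nonincreasing functions of the length \cite[Lemma 9]{T1}. Adding the terms $j=l$, we get $\Theta\cdot\nabla\log\mu\ge-\theta N^{-1}\sum_{i\ne j}\omega_{ij}$. Since $2-a-\theta=a>0$, we conclude by letting $\e\to0$.
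\end{proof}

For $r\in(0,1]$ and $p\ge2$, let $\cM(r,p)$ be the set of measures on $\rr^2$ with mass at most $1$ and finite second moment, which give mass at most $1/(4p)$ to each open ball of radius $2r$. The set $\cC(r,M)=\{m\in\cM(r,2):\int|z|^2\dd m\le M\}$ is weakly compact. The following is proved in Appendix \ref{app:one}.

\begin{lemma}\label{lem:one}
Let $q=\varphi^2\Gamma(m)$ be a probability density and $I=4\int|\nabla\varphi|^2\dd\Gamma(m)$.

(i) If $m\in\cM(r,p)$, then $\|q\|_{L^p(\dd z)}\le C_pr^{-2}(1+I+\int|z|^2q)$.

(ii) If $m\in\cC(r,M)$, then $H(q|\Gamma(m))\le C_{r,M}I$. Moreover $\Gamma$ is weakly continuous on $\cC(r,M)$, and has no fixed point there other than $\rho$.
\end{lemma}

In particular $\rho$ and $\rho_N$ satisfy a logarithmic Sobolev inequality with a constant independent of $N$. Observe also that for $N\ge16$, by counting the pairs in a ball,
\begin{equation}\label{eq:J}
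m\notin\cM(r,2)\quad\Longrightarrow\quad J\ge cr^{-a}.
\end{equation}

\begin{lemma}\label{lem:ent}
We have $H(\nu|\Pi)\le C\E_\nu|x|^2+CN\log(2+I(\nu)/N)$.
\end{lemma}

\begin{proof}
Let $r_i\le1$ be the largest negative or zero power of $2$ such that $m^i\in\cM(r_i,2)$. By \eqref{eq:J}, $\log(1/r_i)\le C\log(2+J)$. Conditioning decreases the differential entropy, so
$$
\int\nu\log\nu\le\sum_i\E_\nu\int q_i\log q_i\le2\sum_i\E_\nu\log\|q_i\|_{L^2}\le CN\log(2+I(\nu)/N),
$$
by Lemma \ref{lem:one}-(i), Jensen's inequality and Lemma \ref{lem:mom}. Next, $-\log\mu\le C(N+|x|^2)$. Finally, comparing $\Pi$ with the standard Gaussian law gives $\log Z_N\le N\log(2\pi)+\E_\Pi\log\mu$. This is at most $CN$, by Lemma \ref{lem:mom} and because $\log\mu\le CNJ$.
\end{proof}

\begin{lemma}\label{lem:start}
(i) Let $\Phi(x)=\la m,e^{|z|^2/4}\ra+N|\bar x|^2$. Then $\E\Phi(Y_s)\le\E\Phi(Y_0)+C$, and $\Phi(Y_s)-Cs$ is a supermartingale if $\E\Phi(Y_0)<\infty$.

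(ii) Assume Proposition \ref{prop:lsi}. There is $c_0>0$ such that $H_s\le e^{-c_0s}H_0$ if $\nu_0$ has a bounded density, and $H_s\le C_ANe^{-c_0s}$ for $s\ge1$ if $\nu_0=\delta_x$ with $x\in\cX_N(A)$.
\end{lemma}

\begin{proof}
(i) The function $\varphi=e^{|z|^2/4}$ is convex, so $\mathsf B_\varphi\le0$, and $\Delta\varphi-z\cdot\nabla\varphi\le C-\varphi$. The process $\sqrt N\,\bar Y$ is a standard Ornstein--Uhlenbeck process. So the drift of $\Phi(Y_s)$ is at most $C-\Phi(Y_s)$.

(ii) The first claim is classical. For the second, we start from $\Pi(\cdot|B(x,1/n))$. By (i) and Lemma \ref{lem:ent}, $H_s\le CN+C\sqrt{NI_s}$. Hence $y=H_s-CN$ satisfies $y'\le-cy^2/N$ as long as it is positive, and $H_1\le C'N$ uniformly in $n$. We let $n\to\infty$, using the Feller property and the lower semicontinuity of the entropy.
\end{proof}

\section{The logarithmic Sobolev inequality}\label{sec:lsi}
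We first exclude metastable states.

\begin{lemma}\label{lem:meta}
If $I(\nu^N)=o(N)$, then $W_2(m,\rho)\to0$ in $\nu^N$-probability.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:mom}, the event $A_M=\{|x|^2/N+J\le M\}$ has probability at least $1-C/M$. By \eqref{eq:J}, on this event $m$ and all the $m^i$ belong to $\cC=\cC(r,M)$ for some $r=r(M)$.

Fix a continuous $\varphi$ with $|\varphi|\le1$. Set $D(m)=\la m-\Gamma(m),\varphi\ra$ and $D_i=D(m^i)\1_{m^i\in\cC}$, which does not depend on $x^i$. By Pinsker's inequality and Lemma \ref{lem:one}-(ii),
$$
\E\Big[\frac1N\sum_iD_i\big(\varphi(x^i)-\la\Gamma(m^i),\varphi\ra\big)\Big]\le C_M\sqrt{I(\nu^N)/N}\longrightarrow0 .
$$
The variable inside the expectation is bounded by $4$. On $A_M$ it equals $D(m)^2+o(1)$, by uniform continuity of $\Gamma$ on $\cC$. So $\limsup\E[\1_{A_M}D(m)^2]\le C/M$. The sets $A_M$ increase, hence this upper limit is $0$ for each $M$. Using countably many $\varphi$, the compactness of $\cC$ and the uniqueness of the fixed point, we get that $m\to\rho$ weakly in probability. Lemma \ref{lem:mom} also gives $\E|x|^2/N\to2-\theta=\int|z|^2\rho$, so the convergence holds for $W_2$.
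\end{proof}

The next lemma is proved in Appendix \ref{app:dec}.

\begin{lemma}\label{lem:dec}
Let $M\ge1$, and let $\kappa=\kappa^c$ be a symmetric kernel such that $\sup_y\|\kappa(\cdot,y)\|_{L^4(\rho)}^2\le1/(32\sqrt M)$. Let $E$ be the set of configurations such that $\int\exp(8\int|\kappa(z,y)|m(\dd y))\rho(\dd z)\le M$. Then, for a universal constant $C$,
$$
\int_Ee^{|\cE_\kappa|}\dd\rho_N\le C\qquad\mbox{and}\qquad\int\exp\Big(N\Big\|\int\kappa(\cdot,y)m(\dd y)\Big\|^2_{L^4(\rho)}\Big)\dd\rho_N\le C .
$$
\end{lemma}

\begin{prop}\label{prop:local}
There are $\e_0,c,C>0$ such that the following holds for all large $N$, with $G_0=G_{\e_0}$.

(i) For all $\Psi\ge0$, $\int_{G_0}\Psi^c\,\dd\Pi\le C(\int_{G_0}\Psi\,\dd\rho_N)^c$.

(ii) If $\nu(G_0)=1$, then $c(1+H(\nu|\rho_N))\le1+H(\nu|\Pi)\le C(1+H(\nu|\rho_N))$.

(iii) If $\nu(G_0)=1$, then $H(\nu|\rho_N)\le C(1+I(\nu))$.
\end{prop}

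\begin{proof}
Let $\sigma\in(0,1/2)$ satisfy $\|\cK\|\le1-2\sigma$, and let $A$ be a large constant depending only on $\sigma$.

\step1 We split the kernel $k$. First, for each $A'\ge1$ there are $\e$ and $C_{A'}$ such that
\begin{equation}\label{eq:expL}
\int\exp\Big(A'\int\Lambda(z,y)m(\dd y)\Big)\rho(\dd z)\le C_{A'}\qquad\mbox{on }G_\e .
\end{equation}
Indeed, for $r$ and then $\e$ small, $m$ gives mass at most $1/A'$ to each chordal ball of radius $2r$. For $z$ in a ball of radius $r$, Jensen's inequality bounds the exponential by $r^{-A'}$ times an average of functions $1/d(z,y)$. These have bounded $\rho$-integrals, and finitely many balls cover the sphere.

By the Stone--Weierstrass theorem, $\Lambda\wedge n$ is within $1/n$ of a symmetric finite sum $\Lambda_0$ of products of Lipschitz functions on the sphere. Let $k_0=2\theta\Lambda_0^c$ and $k_1=k-k_0$. Then $\sup_y\|k_1(\cdot,y)\|_{L^4(\rho)}\to0$ as $n\to\infty$, and $|k_1|\le4\Lambda+1$ for $n$ large. We fix $n$ large enough, depending on $A$, and write
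$$
k_0=\sum_{l\le L}a_l\,e_l\otimes e_l,\qquad a_l\in[-\sigma,1-\sigma],
$$
where the $e_l$ are bounded, Lipschitz and orthonormal in $L^2_0$. We set $S_l=\sqrt N\la m,e_l\ra$ and $v=\int k_1(\cdot,y)m(\dd y)$. Then $\cE_{k_0}=\sum_la_lS_l^2+O(1)$.

\step2 We check that, for $\e_0$ small and $N$ large,
\begin{equation}\label{eq:three}
\int_{G_0}e^{(1-1/A)|S|^2/2}\dd\rho_N+\int_{G_0}e^{A|\cE_{k_1}|}\dd\rho_N+\int e^{AN\|v\|^2_{L^2(\rho)}}\dd\rho_N\le C.
\end{equation}
For the last two terms, we apply Lemma \ref{lem:dec} to $Ak_1$. By \eqref{eq:expL}, we can take $M$ independent of $n$.

For the first term, let $t=1-1/A$ and let $\mathsf g$ be a standard Gaussian vector of $\rr^L$. On $G_0$ we have $|S|\le C_1\e_0\sqrt N$, where $C_1$ depends on the $e_l$. Hence
$$
e^{t|S|^2/2}\le2\,\E_{\mathsf g}\big[e^{\sqrt t\,\mathsf g\cdot S}\,\1_{|\mathsf g|\le C_1\e_0\sqrt N+\sqrt{2L}}\big].
$$
For such $\mathsf g$, we have $\int e^{\sqrt t\,\mathsf g\cdot S}\dd\rho_N\le\exp(\frac t2|\mathsf g|^2\exp(\|\sum\mathsf g_le_l\|_\infty/\sqrt N))$. This is at most $e^{t'|\mathsf g|^2/2}$ with some $t'<1$, if $\e_0$ is small and $N$ is large.

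\step3 We prove (i) and (ii). Let $\bar U=g*\rho-\la\rho,g*\rho\ra$. Then
$$
\frac{\dd\Pi}{\dd\rho_N}=\mathcal Z^{-1}\exp\Big(\frac12\cE_k-\la m,\bar U\ra\Big),
$$
where $\mathcal Z\ge1$ by Jensen's inequality. On $G_0$, $\la m,\bar U\ra$ is bounded, and
$$
-\sigma|S|^2-|\cE_{k_1}|-C\le\cE_k\le(1-\sigma)|S|^2+|\cE_{k_1}|+C .
$$
By \eqref{eq:three} and H\"older's inequality, $\int_{G_0}(e^{(1+\sigma)\cE_k/2}+e^{-\sigma\cE_k/2})\dd\rho_N\le C$ for $A$ large. Since $\Pi(G_0)\to1$ by Lemma \ref{lem:meta}, we deduce that $\mathcal Z\le C$. So the powers $1+\sigma$ and $-\sigma$ of $\dd\Pi/\dd\rho_N$ have bounded $\rho_N$-integrals on $G_0$. H\"older's inequality gives (i), and the entropy inequality gives (ii).

\step4 We prove (iii). By \eqref{eq:mass}, on $G_0$ all the $m^i$ belong to a fixed set $\cC(r,M)$. So $CI(\nu)\ge\sum_i\E_\nu H(q_i|\Gamma(m^i))$ by Lemma \ref{lem:one}-(ii). Now $\Gamma(m^i)$ is proportional to $e^{h_i}\rho$, with
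$$
h_i=\zeta+v-\frac1N\big(k(\cdot,x^i)+\bar U\big),\qquad\zeta=N^{-1/2}\sum_la_lS_le_l ,
$$
which means $h_i=N^{-1}(\sum_{j\ne i}k(\cdot,x^j)-\bar U)$. By tensorization,
$$
CI(\nu)\ge H(\nu|\rho_N)-\E_\nu\cE_k+\sum_i\E_\nu\log\int e^{h_i}\dd\rho-C .
$$
Let $\eta=\sigma^2/8$. For $\e_0$ small, $\|\zeta\|_\infty\le\eta$ on $G_0$. The entropy inequality, applied with the measure $(1+\zeta)\rho$, gives
$$
\log\int e^{h_i}\dd\rho\ge\la h_i,\zeta\ra-\Big(\frac12+\eta\Big)\|\zeta\|^2\ge\Big(\frac12-2\eta\Big)\|\zeta\|^2-\frac{\|v\|^2}{4\eta}-\frac CN .
$$
We have $N\|\zeta\|^2=\sum a_l^2S_l^2$ and $a_l-(\frac12-2\eta)a_l^2\le\frac12(1-\sigma^2/2)$. Therefore
$$
CI(\nu)+C\ge H(\nu|\rho_N)-\E_\nu\Big[\Big(1-\frac{\sigma^2}2\Big)\frac{|S|^2}2+|\cE_{k_1}|+\frac{N\|v\|^2}{4\eta}\Big].
$$
By \eqref{eq:three}, the expectation is at most $\big(\frac{1-\sigma^2/2}{1-1/A}+\frac1A+\frac1{4\eta A}\big)H(\nu|\rho_N)+C$. The coefficient is less than $1$ for $A$ large.
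\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lsi}]
If $\nu(G_0)=1$, then $H(\nu|\Pi)\le C(1+I(\nu))$ by Proposition \ref{prop:local}. If $\nu(G_{\e_0/2})=0$ and $N$ is large, then $I(\nu)\ge cN$ by Lemma \ref{lem:meta}, so that $H(\nu|\Pi)\le CI(\nu)$ by Lemmas \ref{lem:mom} and \ref{lem:ent}.

Take two Lipschitz functions $\chi_1,\chi_2$ of $W_2(m,\rho)$ with $\chi_1^2+\chi_2^2=1$, vanishing outside $G_0$ and on $G_{\e_0/2}$ respectively. Since $\Ent$ is subadditive,
$$
\Ent_\Pi(F^2)\le\Ent_\Pi(\chi_1^2F^2)+\Ent_\Pi(\chi_2^2F^2)\le C\int(|\nabla F|^2+F^2)\,\dd\Pi .
$$
We conclude by Theorem \ref{thm:gap} and Rothaus' lemma.
\end{proof}

We record a consequence. By Gaussian concentration and Lemma \ref{lem:meta}, $\Pi(G_0^c)\le e^{-cN}$. Under $\rho_N$, the means of $W_1(m,\rho)$ and $W_2(m,\rho)$ are at most $CN^{-1/2}\log N$ and $CN^{-1/4}$ \cite[Theorem 1]{FG}. So Gaussian concentration under $\rho_N$ and Proposition \ref{prop:local}-(i) give
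\begin{equation}\label{eq:conc}
\Pi(W_j(m,\rho)>t)\le Ce^{-cNt^2},\qquad j=1,2,
\end{equation}
for $t\le1$ larger than twice these respective bounds. The same holds for the empirical measure of any given set of at least $N/3$ particles.

\section{Sharp decay of the entropy}\label{sec:sharp}
We need pointwise bounds on the two linear semigroups. They are proved in Appendix \ref{app:lin}.

\begin{lemma}\label{lem:lin}
(i) For $\psi\in L^2_0$ and $u\ge C\log(2+|z|)$, we have $|P_u\psi(z)|\le C\la z\ra^Ce^{-\lambda_*u}\|\psi\|_{L^2(\rho)}$.

(ii) Let $\varphi\in L^2_0$ be smooth, with derivatives of orders $1,2,3$ bounded by $1$, and with $\int\nabla\varphi\,\dd\rho=0$. Then $\varphi_u=e^{u\cA}\varphi$ is $C^{1,2}$, and $|\varphi_u|+|\nabla\varphi_u|+|\nabla^2\varphi_u|\le C(1+u)\la z\ra^Ce^{-\lambda_*u}$.

(iii) The eigenfunctions of $\cL$ and $\cA$ are $C^2$, with polynomially bounded derivatives up to order $2$.
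\end{lemma}

\begin{defi}
A probability $\nu$ is $(A,b)$-admissible if $\E_\nu\Phi\le A$ and $\dd\nu/\dd\Pi\le\exp(N^b)$.
\end{defi}

In this section we fix $A$ and $0<b\le b_0<1$, and $\nu_0$ is $(A,b)$-admissible. Then every $\nu_s$ is $(A+C,b)$-admissible, and $H_s\le N^b$. We write $p\lesssim q$ if $p\le N^{o(1)}q$, uniformly in $\nu_0$ and in the times, which all lie in $[0,2\log N]$. A quantity is \emph{negligible} if it is $O(N^{-n})$ for every $n$.

\begin{prop}\label{prop:sharp}
For $u\le\log N$, we have $H_u\lesssim\sM_u:=N^be^{-2\lambda_*u}+N^{2b-1}+1$.
\end{prop}

\begin{proof}
Set $\beta=(1-b_0)/8$, $G=G_{N^{-\beta}}$, $R=\log N$ and $B_R=B(0,R)$.

\step0 We show that, outside an event of negligible probability,
\begin{equation}\label{eq:good}
Y_s\in G_{N^{-\beta}/2}\cap B_R^N\qquad\mbox{for all }s\le2\log N .
\end{equation}
For $B_R^N$, we use the supermartingale of Lemma \ref{lem:start}. For the other set we use the maximal inequality of Kipnis and Varadhan \cite{KV}: for the stationary process and $\chi\in\mathcal D$ continuous,
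$$
\mathbb P_\Pi\Big(\sup_{s\le T}\chi(Y_s)\ge1\Big)\le C\Big(\int(\chi^2+T|\nabla\chi|^2)\,\dd\Pi\Big)^{1/2}.
$$
We take for $\chi$ a Lipschitz function of $W_2(m,\rho)$, vanishing on $G_{N^{-\beta}/4}$ and equal to $1$ outside $G_{N^{-\beta}/2}$. By \eqref{eq:conc} and admissibility, the probability of exit is at most $C\exp(N^b-cN^{1-2\beta})$, and $1-2\beta>b$.

\step1 We show that if $\|\varphi\|_{C^3_b}\le1$, then
\begin{equation}\label{eq:macro}
N\,\E\la\xi_u,\varphi\ra^2\lesssim\sM_u .
\end{equation}
Let $\kappa$ be a symmetric kernel bounded by $1$. By Lemma \ref{lem:dec} and Proposition \ref{prop:local}-(i), $\int_{G_0}e^{c|\cE_\kappa|}\dd\Pi\le C$. By admissibility, $\nu_s(G_0\cap\{|\cE_\kappa|>t\})\le Ce^{N^b-ct}$, whence
\begin{equation}\label{eq:quad}
\E\,\cE_\kappa(Y_s)^2\lesssim N^{2b}.
\end{equation}
This remains true if $|\kappa|\le C(\la z\ra\la y\ra)^C$. Indeed we can restrict $\kappa$ to $B_R\times B_R$, the error being negligible because $\E\Phi(Y_s)$ is bounded. With $\kappa=\psi\otimes\psi$, we also get $N\E\la\xi_s,\psi\ra^2\lesssim N^b$ whenever $|\psi|\le C\la z\ra^C$.

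Since $N\E|\bar Y_u|^2\le C$, we may subtract an affine function from $\varphi$, and assume that Lemma \ref{lem:lin}-(ii) applies. It\^o's formula and \eqref{eq:A} give, for $\psi\in C^2$ with polynomially bounded derivatives,
\begin{equation}\label{eq:ito}
\dd\la\xi_s,\psi\ra=\Big[\la\xi_s,\cA\psi\ra+\frac1N\cE_{\mathsf B_\psi}(Y_s)+\frac1N\la\rho-2m_s,\bar{\mathsf B}_\psi\ra\Big]\dd s+\frac{\sqrt2}N\sum_i\nabla\psi(Y^i_s)\cdot\dd B^i_s .
\end{equation}
We apply it with $\psi=\varphi_{u-s}$, so that the term with $\cA$ cancels. The kernel $\mathsf B_\psi$ is controlled by $\nabla^2\psi$. In $L^2(\mathbb P)$, the initial term is $\lesssim N^{(b-1)/2}e^{-\lambda_*u}$. The quadratic term is $\lesssim N^{b-1}$ by \eqref{eq:quad}, and the two other terms are $O(N^{-1/2})$. This proves \eqref{eq:macro}.

\step2 We estimate the fluctuating part of the drift. Write
\begin{equation}\label{eq:alpha}
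\dd Y^i_s=\sqrt2\,\dd B^i_s-\nabla V(Y^i_s)\,\dd s+\alpha^i(Y_s)\,\dd s,\qquad\alpha^i(x)=\nabla g*(m^i-\rho)(x^i).
\end{equation}
Let $\omega$ be smooth and nondecreasing, constant near $0$, with $\omega(r)\ge r$ for all $r$ and $\omega(r)=r$ for $r\ge1$. Put $g_r(z)=-2\theta\log(r\omega(|z|/r))$. Let $\ell=N^{-30}$, and let $\delta\ge N^{-\beta/4}$ be a fixed negative power of $N$. We define
$$
u^{\rm lo}=\nabla g_\delta*\xi,\qquad u^{\rm sh}=\nabla(g_\ell-g_\delta)*\xi,\qquad\mathsf r^i=\alpha^i-u^{\rm lo}(x^i)-u^{\rm sh}(x^i).
$$
We claim that under $\nu_s$,
\begin{align}
\E\Big[\1_G\sum_i|\mathsf r^i|\Big]&\le C\ell^{1/3}(N+I_s),\label{eq:rem}\\
\E\Big[\1_G\sum_i|u^{\rm lo}(x^i)|^2\Big]&\lesssim\delta^{-8}\sM_s+\delta I_s,\label{eq:lo}\\
\E\Big[\1_G\sum_i|u^{\rm sh}(x^i)|^2\Big]&\lesssim\delta^{1/4}(H_s+I_s)+1.\label{eq:sh}
\end{align}

For each fixed $p$, by \eqref{eq:mass}, all the $m^i$ belong to $\cM(r_p,p)$ on $G$, for some $r_p>0$. We condition on the particles other than $x^i$ and apply Lemma \ref{lem:one}-(i) with $p=3$. Since $\|\nabla(g-g_\ell)\|_{L^{3/2}}\le C\ell^{1/3}$, this gives \eqref{eq:rem}.

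Let now $u=w*\xi$ stand for $u^{\rm lo}$ or $u^{\rm sh}$, and let $u_i=w*(m^i-\rho)$. The function $u_i$ does not depend on $x^i$. We have $u_i(x^i)=u(x^i)$ and $\|u-u_i\|^2_{L^2(B_R)}\lesssim N^{-2}$. On $G$, we have $\|u^{\rm lo}\|_\infty\le C\delta^{-2}N^{-\beta}\le C\delta^2$. Also, balls of radius $6\delta$ have $m$-mass at most $C\delta^2$ by \eqref{eq:mass}, so that $\|u^{\rm sh}\|^2_{L^2}\le C\delta^2\log N$ by the Cauchy--Schwarz inequality. Hence $G$ is contained in
$$
E_i=\{m^i\in\cM(r_p,p),\ \|u_i\|^2_{L^2(B_R)}\le\delta\},
$$
which does not depend on $x^i$. As $\|u_i\|_\infty\le C/\ell$, H\"older's inequality and Lemma \ref{lem:one}-(i) give, on $E_i$,
$$
\int_{B_R}|u_i|^2q_i\le C_pN^{61/p}\Big(\|u_i\|^2_{L^2(B_R)}+\frac1N\Big)\Big(1+I^{(i)}+\int|z|^2q_i\Big).
$$
Here $p$ is arbitrary. Summing over $i$ and discarding negligible events, we obtain
\begin{equation}\label{eq:cost}
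\E\Big[\1_G\sum_i|u(x^i)|^2\Big]\lesssim N\,\E\big[\1_G\|u\|^2_{L^2(B_R)}\big]+\delta I_s+1 .
\end{equation}
Since $\|\nabla g_\delta\|_{C^3_b}\le C\delta^{-4}$, estimate \eqref{eq:lo} follows from \eqref{eq:cost} and \eqref{eq:macro}.

For the short range part, $N\|u^{\rm sh}\|^2_{L^2}=\cE_\kappa+O(\log N)$, where
$$
\kappa(z,y)=\int w(t-z)\cdot w(t-y)\,\dd t,\qquad|\kappa(z,y)|\le C\log^+\frac{3\delta}{|z-y|}.
$$
Lemma \ref{lem:dec} applies to $\delta^{-1/4}\kappa^c$, with a fixed $M$ and with $G\subset E$. Indeed, the $L^4$ norms are $O(\delta^{1/4})$, and the exponential bound follows from \eqref{eq:jensen} with $r=3\delta$, the local mass being $O(\delta^2)$. By Proposition \ref{prop:local}-(i) and the entropy inequality, $\E[\1_G|\cE_\kappa|]\le C\delta^{1/4}(H_s+1)$. This proves \eqref{eq:sh}.

\step3 Let $T=\eta\log N$ and $\delta=e^{-8(\kappa_0+\lambda_*)T}$, where $\eta>0$ is small enough that $\delta\ge N^{-\beta/4}$. Fix $u\le\log N$. We show that for $s\in[u+T,u+T+1]$, with $C_1$ independent of $\eta$,
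\begin{equation}\label{eq:W}
W_2^2(\nu_s,\rho_N)\lesssim D:=e^{-2\lambda_*T}H_u+e^{C_1T}\sM_u .
\end{equation}
Let $Z$ solve \eqref{eq:alpha} without the term $\alpha$, with the same Brownian motions and with $Z_u=Y_u$. By Gronwall's lemma, $|Y_s-Z_s|\le e^{\kappa_0(T+1)}\int_u^s|\alpha(Y_v)|\,\dd v$. Recall that $\int_u^\infty I_v\,\dd v\le H_u\le N$. By \eqref{eq:good} and \eqref{eq:rem}, outside an event of probability $N^{-7}$, the path stays in $G$ and $\int_u^s|\mathsf r|\,\dd v\le1$. That event contributes $O(1)$ to $\E|Y_s-Z_s|^2$, because the fourth moments of $|Y_s|$ and $|Z_s|$ are $O(N^2)$. So \eqref{eq:lo} and \eqref{eq:sh} give
$$
\E|Y_s-Z_s|^2\lesssim e^{2\kappa_0T}\big(\delta^{-8}\sM_u+\delta^{1/4}H_u\big)\lesssim D .
$$

It remains to treat $Z$. Up to a negligible error in $W_2$, we may replace $\nu_u$ by $\tilde\nu=\nu_u(\cdot|G\cap B_R^N)$. By Proposition \ref{prop:local}-(ii), $H(\tilde\nu|\rho_N)\le C(H_u+1)$. Let $t\ge T$, let $q$ be a probability on $B_R$, and set $\rho_R=\rho(\cdot|B_R)$. By Lemma \ref{lem:lin}-(i) and duality,
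$$
\Big\|\frac{qP_t}\rho-1\Big\|_{L^2(\rho)}\le CR^Ce^{-\lambda_*T}\|q-\rho_R\|_{TV}+\Big\|\frac{\rho_R}\rho-1\Big\|_{L^2(\rho)} .
$$
The last term is negligible, and $\|q-\rho_R\|^2_{TV}\le H(q|\rho_R)\le H(q|\rho)$. Hence $H(qP_t|\rho)\lesssim e^{-2\lambda_*T}H(q|\rho)+1/N$. We apply this to the law of $x^i$ given $x^1,\dots,x^{i-1}$ under $\tilde\nu$. The chain rule and the convexity of the entropy give
$$
H(\tilde\nu P_t^{\otimes N}|\rho_N)\lesssim e^{-2\lambda_*T}H(\tilde\nu|\rho_N)+1 .
$$
The transport inequality for $\rho_N$ then proves \eqref{eq:W}.

\step4 We go back from $W_2$ to the entropy, by showing that for a.e. $s\in[u+T,u+T+1]$,
\begin{equation}\label{eq:hwi}
H_s\le I_s/\log^2N+N^{o(1)}D .
\end{equation}
We may assume $I_s\le N^2$, since $H_s\le N$. Let $\chi\in[0,1]$ equal $1$ on $G_{N^{-\beta}/2}$ and $0$ outside $G$, with $|\nabla\chi|\le1$. Set
$$
\mathsf w=\exp\Big(-\frac1{2N}\sum_{i\ne j}(g-g_\ell)(x^i-x^j)\Big)\le1,\qquad\nu'=\frac{\chi^2\mathsf w\,\nu_s}{\E_{\nu_s}[\chi^2\mathsf w]} .
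$$
As for \eqref{eq:rem}, $\E[\1_G\log(1/\mathsf w)]\le C\ell(N+I_s)$. So $\nu_s=(1-\vartheta)\nu'+\vartheta\nu''$ for some probability $\nu''$ and some $\vartheta\le N^{-20}$. By the moment bounds, $W_2(\nu',\nu_s)\le1$. By convexity, admissibility and Proposition \ref{prop:local}-(ii),
$$
H_s\le H(\nu'|\Pi)+1\le C(H(\nu'|\rho_N)+1).
$$
The gradient in $x^i$ of $\log(\mathsf w\,\dd\Pi/\dd\rho_N)$ equals $u^{\rm lo}(x^i)+u^{\rm sh}(x^i)+O(\ell)$. So by \eqref{eq:lo} and \eqref{eq:sh}, the Fisher information $I'$ of $\nu'$ relative to $\rho_N$ is at most $CI_s+N^{o(1)}D$. Since $\nabla^2V\ge-\kappa_0$, the HWI inequality \cite{OV} reads
$$
H(\nu'|\rho_N)\le W_2(\nu',\rho_N)\sqrt{I'}+\frac{\kappa_0}2W_2^2(\nu',\rho_N).
$$
With \eqref{eq:W} and Young's inequality, this gives \eqref{eq:hwi}.

\step5 Since $\frac{\dd}{\dd s}H_s=-I_s$, Gronwall's lemma and \eqref{eq:hwi} yield
$$
H_{u+T+1}\lesssim e^{-2\lambda_*T}H_u+e^{C_1T}\sM_u .
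$$
We iterate this at most $1/\eta$ times, starting from $H_0\le N^b$. As $H$ is nonincreasing, we get $H_u\lesssim N^{C\eta}\sM_u$ for all $u\le\log N$, with $C$ independent of $\eta$. This concludes, because $\eta$ is arbitrarily small.
\end{proof}

For the lower bound we follow the slowest mode. Let $\psi$ be a real eigenfunction with eigenvalue $\lambda_*$. If it is an eigenfunction of $-\cA$, we set $\sigma_i=1$ for all $i$. Otherwise it is an eigenfunction of $-\cL$, and we give $\sigma_i$ each of the values $1$ and $-1$ exactly $\lfloor N/2\rfloor$ times, with $\sigma_N=0$ if $N$ is odd. We put
$$
\Sigma(x)=\frac1N\sum_i\sigma_i\psi(x^i).
$$

\begin{lemma}\label{lem:slow}
There is $c_1=c_1(b_0)>0$ such that for each $u=u_N\le\log N$ and each $\e>0$, with probability tending to $1$,
$$
|\Sigma(Y_u)-e^{-\lambda_*u}\Sigma(Y_0)|\le N^\e\big(N^{(b-1)/2-c_1}+N^{-1/2}\big).
$$
\end{lemma}

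\begin{proof}
In the first case, \eqref{eq:ito} and \eqref{eq:quad} show that the error is $\lesssim N^{b-1}+N^{-1/2}$ in $L^2(\mathbb P)$.

In the second case, by \eqref{eq:alpha}, the error is a martingale term of order $N^{-1/2}$ plus
$$
\int_0^ue^{-\lambda_*(u-s)}\frac1N\sum_i\sigma_i\nabla\psi(Y^i_s)\cdot\alpha^i(Y_s)\,\dd s .
$$
We work on the event \eqref{eq:good}, where $|\nabla\psi(Y^i_s)|\lesssim1$, and we split $\alpha$ as in Step 2 with $\delta=N^{-\beta/4}$. By \eqref{eq:rem}, the mean contribution of $\mathsf r$ is $O(1/N)$. By \eqref{eq:sh} and the Cauchy--Schwarz inequality, that of $u^{\rm sh}$ is $\lesssim\delta^{1/8}N^{(b-1)/2}+N^{-1/2}$.

Let $m^\pm$ be the empirical measures of the two groups $\{\sigma_i=\pm1\}$. The function $\nabla\psi\cdot u^{\rm lo}$ has Lipschitz constant $\lesssim\delta^{-3}W_1(m,\rho)$ on $B_R$. So the term with $u^{\rm lo}$ is $\lesssim\delta^{-3}W_1(m,\rho)W_1(m^+,m^-)$. By \eqref{eq:conc} and admissibility, at each time both distances are $\lesssim N^{(b-1)/2}$ outside a negligible event. The mean contribution of $u^{\rm lo}$ is thus $\lesssim\delta^{-3}N^{b-1}$. We can take $c_1=\beta/32$.
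\end{proof}

\section{Proof of the main theorem}\label{sec:end}
\step1 We iterate Proposition \ref{prop:sharp}. If $\nu$ has density $f$ with respect to $\Pi$, then $\int f\log^+f\,\dd\Pi\le H(\nu|\Pi)+1$. Hence, if $\E_\nu\Phi\le A$ and $H(\nu|\Pi)\le N^{b'}$ with $0\le b'<b$, the set $\{f\le\exp(N^b)/2\}$ has probability $1-O(N^{b'-b})$. Conditioned on this set, $\nu$ is $(2A,b)$-admissible.

Fix $b_0<1$ and a small $\eta\in(0,1-b_0]$, and let $\nu_0$ be $(A,b_0)$-admissible. Set
$$
\Delta=\frac{\eta\log N}{2\lambda_*},\qquad b_k=b_0-k(\eta-\eta^2).
$$
If $\eta\le b_{k-1}\le b_0$, then $(2b_{k-1}-1)^+\le b_{k-1}-\eta=b_k-\eta^2$. So by Proposition \ref{prop:sharp}, an $(A,b_{k-1})$-admissible law has entropy $\lesssim N^{b_k-\eta^2}$ after time $\Delta$. By induction, as long as $b_{k-1}\ge\eta$, there are decreasing events $\Omega_k\in\sigma(Y_s,s\le k\Delta)$ such that:
\begin{equation}\label{eq:iter}
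\mathbb P(\Omega_k^c)\le N^{-c},\qquad\Law(Y_{k\Delta}|\Omega_k)\mbox{ is }(A_k,b_k)\mbox{-admissible}.
\end{equation}
The constants $A_k$ do not depend on $N$, and $k\le1/(\eta-\eta^2)$.

\step2 We prove (i). Let $x\in\cX_N(A)$ and $b_0=1-\eta$. By Lemma \ref{lem:start}, the entropy is at most $N^{1-2\eta}$ at time $(3\eta/c_0)\log N$. After a conditioning as in Step 1, the law is admissible with exponent $b_0$. We apply \eqref{eq:iter} until $b_k<\eta$, which takes a time at most $(\log N)/(2\lambda_*(1-\eta))$. The conditional entropy is then at most $N^\eta$. After a further time $(2\eta/c_0)\log N$, it is at most $N^{-\eta}$ by Lemma \ref{lem:start}. By Pinsker's inequality, and since the total variation distance is nonincreasing,
$$
\|\Law_x(Y_s)-\Pi\|_{TV}\le N^{-c}\qquad\mbox{for all }s\ge\Big(\frac1{2\lambda_*(1-\eta)}+\frac{5\eta}{c_0}\Big)\log N .
$$
For $\eta$ small, the factor is less than $\gamma/2$. This is (i), because $1+t=e^{2s}$.

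\step3 We prove (iii). The process $Y$ started from $x$ is the process started from $(x^i-\bar x)_i\in\cX_N(2A)$, with each particle translated by $e^{-s}\bar x$. Since $\lambda_*>1$, point (i) applies at time $s=\frac12\log N+r$. So we only have to compare $\Pi$ with its translate by $N^{-1/2}e^{-r}\bar x$. Under $\Pi$, the barycenter is Gaussian with covariance $N^{-1}\mathrm{Id}$, and is independent of the centered configuration. The distance is therefore $\operatorname{erf}(|\bar x|e^{-r}/\sqrt8)$.

\step4 We prove (ii). Let $0<\gamma<1/\lambda_*$. We fix $b_0\in(\lambda_*\gamma,1)$, and then $\eta>0$ such that $3\eta<\min(c_1,b_0-\lambda_*\gamma,1-b_0)$. Let $\zeta\in L^2_0$ be bounded, with $\int\zeta\psi\,\dd\rho=1$. If $\psi$ is an eigenfunction of $-\cA$, it is not affine, and we also require $\int z\zeta\,\dd\rho=0$. We start from
$$
\nu^\pm=\bigotimes_i(1\pm\tau\sigma_i\zeta)\rho,\qquad\tau=N^{(b_0-1)/2-\eta}.
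$$
Under these laws $\E\bar x=0$, $\E\Phi\le C$, and $\Sigma=\pm\tau(1+o(1))$ in probability. Moreover $H(\nu^\pm|\rho_N)\le CN^{b_0-2\eta}$, so that $\nu^\pm(G_0)\to1$. By Proposition \ref{prop:local}-(ii) and Step 1, $\nu^\pm$ is admissible with exponent $b_0$, after conditioning on an event whose probability tends to $1$.

Let $n$ be the first integer such that $n\Delta\ge\frac\gamma2\log N$. Then $n\eta\le\lambda_*\gamma+\eta$ and $b_{n-1}\ge\eta$, so \eqref{eq:iter} holds for $k\le n$. For $1\le k\le n$, the quantity $\tau_k=\tau e^{-\lambda_*k\Delta}=\tau N^{-k\eta/2}$ satisfies
$$
\tau_k\ge N^{(b_{k-1}-1)/2-3\eta}\qquad\mbox{and}\qquad\tau_k\ge N^{-1/2+c}.
$$
We apply Lemma \ref{lem:slow} on each interval $[(k-1)\Delta,k\Delta]$, conditionally on $\Omega_{k-1}$. The error is $o(\tau_k)$ at each step. Hence $\Sigma(Y_{n\Delta})=\pm\tau_n(1+o(1))$ in probability.

By averaging, there are deterministic configurations $x^\pm\in B_R^N$, with $|\bar x^\pm|\le RN^{-1/2}$ and $R=\log N$, from which $\pm\Sigma(Y_{n\Delta})\ge\tau_n/2$ and $Y_{n\Delta}\in B_R^N$ with probability tending to $1$. Centering $x^\pm$ changes $\Sigma(Y_{n\Delta})$ by $\lesssim N^{-1/2}=o(N^{-c/2}\tau_n)$. We thus have two points of $\cX_N(2R)$ whose laws at time $e^{2n\Delta}-1\ge N^\gamma-1$ are at distance $1-o(1)$. By scaling, $d_N((N^\gamma-1)/(4R^2))\to1$. This concludes, since $d_N$ is nonincreasing and $\gamma<1/\lambda_*$ is arbitrary.\qed

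\appendix
\section{Proofs of technical results}

\subsection{The Dirichlet form of $Y$}\label{app:mehler}
Let $F\in C_c^\infty$ and $u_t(x)=\E_x[F(X_t)]$. By scaling,
$$
v_s(y):=\E_y[F(Y_s)]=u_{1-e^{-2s}}(e^{-s}y).
$$
Since $\mu$ is homogeneous and $\la y\ra^2e^{-|y|^2/2}$ is bounded, $s\mapsto v_s$ is continuous in $\mathcal D$ and differentiable in $L^2(\Pi)$. Let $\phi\in C_c^\infty$. We test the equation of $u$ against the rescaled version of $\phi e^{-|y|^2/2}$. The two terms containing $y\cdot\nabla v_s$ cancel, and we find $\int\phi\,\partial_sv_s\,\dd\Pi=-\int\nabla\phi\cdot\nabla v_s\,\dd\Pi$. This characterizes the semigroup of the form.

\subsection{Proof of Lemma \ref{lem:one}}\label{app:one}
\step1 Let $L_r(z)=\log^+(r/|z|)$. We tile the plane by squares $Q$ of side $r$, and call $B_Q$ the concentric balls of radius $2r$. Suppose that $m(B_Q)\le\mathfrak m$, and let $\bar m=m(\cdot|B_Q)$. By convexity, for $z\in Q$ and $A>0$,
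\begin{equation}\label{eq:jensen}
0\le e^{AL_r*m(z)}-1\le\frac{m(B_Q)}{\mathfrak m}\int\big(e^{A\mathfrak mL_r(z-y)}-1\big)\bar m(\dd y).
\end{equation}
Let $w=e^{2\theta L_r*m}\ge1$ with $m\in\cM(r,p)$. Since $\theta<2$, we get $\|w-1\|_{L^{2p}(Q)}\le C_pr^{1/p}m(B_Q)$. The Sobolev inequality gives $\|\phi\|^2_{L^{4p}(Q)}\le C_pr^{1/p-2}\int_Q(\phi^2+r^2|\nabla\phi|^2)$. Summing over the squares,
\begin{equation}\label{eq:sob}
\|\phi^2w\|_{L^p}\le C_pr^{-2}\int(\phi^2+r^2|\nabla\phi|^2).
\end{equation}
We have $\Gamma(m)=we^{-W}$ with $|\nabla W-z|\le4/r$. We apply \eqref{eq:sob} to $\phi=\varphi e^{-W/2}$, use that $w\ge1$, and obtain (i).

\step2 Let $m\in\cC(r,M)$; the constants now depend on $r$ and $M$. Then $W$ differs by a uniformly bounded function from $W_0=|z|^2/2+2\theta m(\rr^2)\log\la z\ra$. So it suffices to prove the logarithmic Sobolev inequality for $w\varsigma$, where $\varsigma=e^{-W_0}\dd z$. The mass of $w\varsigma$ is bounded above and below.

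Let $\phi=\psi e^{-W_0/2}$. An integration by parts gives
$$
\mathcal N:=\int(|\nabla\phi|^2+\la z\ra^2\phi^2)\le C\int(\psi^2+|\nabla\psi|^2)\,\dd\varsigma .
$$
Since $m(B_Q)\le C\la z\ra^{-2}$ for $z\in Q$, Step 1 gives $\int\la z\ra^2\phi^2w+\|\phi^2w\|_{L^2}\le C\mathcal N$. The function $W_0$ is a bounded perturbation of a uniformly convex one, so $\varsigma$ satisfies a Poincar\'e inequality. Applying the above bounds to a $\varsigma$-centered $\psi$, we get a Poincar\'e inequality for $w\varsigma$. If $q=\phi^2w$ has mass $1$, then
$$
\int\psi^2\log\psi^2\,w\,\dd\varsigma\le\log\int q^2+\int W_0\,q\le C\mathcal N+C .
$$
This is a defective logarithmic Sobolev inequality, and Rothaus' lemma tightens it.

\step3 If $m_n\to m$ weakly in $\cC(r,M)$, then $g*m_n\to g*m$ in $L^1_{loc}$. The functions $e^{g*m_n}\le Cw_n$ are bounded in $L^4(Q)$, uniformly in $Q$. So $\Gamma(m_n)\to\Gamma(m)$ in $L^1$. If $m=\Gamma(m)$, the same bound shows that $m\in L^4$. Then $g*m$ is bounded above, so $m$ is bounded, and $m=\rho$.\qed

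\subsection{Proof of Lemma \ref{lem:dec}}\label{app:dec}
Let $\delta=\sup_y\|\kappa(\cdot,y)\|_{L^4(\rho)}$. For a set $\mathcal I$ of indices, let $u=N^{-1}\sum_{j\notin\mathcal I}\kappa(\cdot,x^j)$, and write $\|u\|$ for its $L^4(\rho)$ norm. Under $\rho_N$ we have $\E\|u\|^4\le4\delta^4/N^2$. Changing one coordinate changes $\|u\|$ by at most $2\delta/N$. By the bounded differences inequality, $\mathbb P(\sqrt N\|u\|/\delta\ge\sqrt2+t)\le e^{-t^2/2}$. Hence
$$
\E\exp\big(8\sqrt MN\|u\|^2\big)\le\E\exp\big(N\|u\|^2/(4\delta^2)\big)\le C .
$$
With $\mathcal I=\emptyset$, this gives the second claim.

Next, $\cE_\kappa$ is the average over all $\mathcal I$ of $4\sum_{i\in\mathcal I}u(x^i)$. By Jensen's inequality, it suffices to bound $\int_E\exp(\pm4\sum_{i\in\mathcal I}u(x^i))\,\dd\rho_N$. The set $E$ is contained in $\{\int e^{8|u|}\dd\rho\le M\}$, which depends only on $(x^j)_{j\notin\mathcal I}$. On this set, since $u$ is centered,
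$$
\int e^{\pm4u}\dd\rho\le1+8\int u^2e^{4|u|}\dd\rho\le\exp\big(8\sqrt M\|u\|^2\big).
$$
We integrate first in $(x^i)_{i\in\mathcal I}$, and conclude by the previous bound.\qed

\subsection{Proof of Lemma \ref{lem:lin}}\label{app:lin}
(i) Since $\nabla^2V\ge-\kappa_0$, F.-Y.~Wang's Harnack inequality $(P_1h(z))^2\le e^{C|z-y|^2}P_1h^2(y)$ holds \cite{BGL}. We apply it to $|h|^{p/2}$ and integrate in $y$ over the unit ball. With $p=2+|z|^2$, this gives $|P_1h(z)|\le C\|h\|_{L^p(\rho)}$. By hypercontractivity, $P_{C\log p}$ is a contraction from $L^2(\rho)$ to $L^p(\rho)$. For the remaining time we use that the gap of $\cL$ is at least $\lambda_*$.

(ii) The drift of $\cL$ has bounded derivatives of all positive orders. Differentiating the flow and using Bismut's formula \cite{EL}, we have for $u\le1$ and $j=1,2$,
$$
\|\nabla P_uh\|_\infty+\sqrt u\,\|\nabla^2P_uh\|_\infty\le C\|\nabla h\|_\infty,\qquad|\nabla^jP_1h|\le C(P_1h^2)^{1/2}.
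$$
Moreover $\|\nabla^2P_u\varphi\|_\infty\le C$ for $u\le1$. If $h\in L^2_0$ is $1$-Lipschitz, then $|P_uh(z)|\le C\la z\ra$ for all $u$. With (i), we deduce that for all $u>0$,
\begin{equation}\label{eq:Pu}
|P_uh|+|\nabla P_uh|+\sqrt{u\wedge1}\,|\nabla^2P_uh|\le C\la z\ra^Ce^{-\lambda_*u}.
\end{equation}
Now $\varphi$ belongs to the domain of $\cA$, and is orthogonal in $\cH$ to the linear functions. So $\|\cA\varphi_u\|_\cH\le Ce^{-\lambda_*u}$. The function $\zeta_u=-\cL\varphi_u$ satisfies $\zeta_u=\cK\zeta_u-\cA\varphi_u$. Since $\|\cK\|<1$ and $\cK$ maps $L^2_0$ into $\cH$, we get $\|\zeta_u\|_\cH\le Ce^{-\lambda_*u}$. The same bound follows for $\sqrt\rho\,\zeta_u$ in $H^1(\rr^2)$, then for $\rho\zeta_u$ in $L^1\cap L^3$, and finally for $\|\nabla\cK\zeta_u\|_\infty$. All these functions depend continuously on $u$ in the corresponding norms. We conclude by \eqref{eq:Pu} and Duhamel's formula
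$$
\varphi_u=P_u\varphi+\int_0^uP_{u-s}\cK\zeta_s\,\dd s .
$$

(iii) Let $\psi$ be an eigenfunction with eigenvalue $-\lambda$. Then $\psi=e^{\lambda u}(P_u\psi+\int_0^ue^{-\lambda s}P_{u-s}h\,\dd s)$. Here $h=0$ in the case of $\cL$, and $h=-\cK\cL\psi$ is bounded and Lipschitz in the case of $\cA$. Taking $u=C\log(2+|z|)$ and using (i), we see that $\psi$ has polynomial growth. Taking $u=1$, we get the same for its derivatives.\qed

\end{document}
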